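\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand{\Z}{\mathbb Z}\newcommand{\Qp}{\mathbb Q_p}\newcommand{\Fp}{\mathbb F_p}
\newcommand{\PP}{\mathbb P}\newcommand{\TT}{\mathbb T}\newcommand{\BB}{\mathbb B}
\newcommand{\OO}{\mathcal O}\newcommand{\bB}{\mathbf B}\newcommand{\fm}{\mathfrak m}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\eps}{\varepsilon}\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ab}{ab}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\BC}{BC}
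\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}\newtheorem{lem}[thm]{Lemma}\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}

\title{Generic vanishing for the mod $p$ Jacquet--Langlands functor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that Scholze's mod $p$ Jacquet--Langlands functor for $\GL_n(K)$ is concentrated in the middle degree up to representations of large codimension. For every admissible representation and every $j\geq1$, the cohomology in degrees $n-1\pm j$ has Gelfand--Kirillov dimension at most $[K:\Qp](n(n-1-j)+1)$. There is no restriction on $p$ or $K$, and supersingular representations are allowed. The proof attaches Higgs fields on the Fargues--Fontaine curve to admissible representations, and shows that those occurring below the middle degree have a large eigenspace at every point.
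\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Let $K/\Qp$ be an extension of finite degree $\nu$, let $n\geq2$, and let $D/K$ be the division algebra of invariant $1/n$. From an admissible $\Fp$-representation $\rho$ of $\GL_n(K)$, Scholze \cite{Sch18} constructs admissible $D^\times$-representations
\[
\cJ^i(\rho)=H^i_{\text{\'et}}(\PP^{n-1},\cF_\rho),\qquad 0\leq i\leq 2n-2 .
\]
The Jacquet--Langlands transfer of $\rho$ should live in degree $n-1$. The other degrees can be nonzero, and a basic problem is to understand how large they can be.

Vanishing theorems are known for parabolic inductions. They come from perfectoid quotients of the Lubin--Tate tower \cite{Lud17,JLH21,HM22}. Most recently, Yi \cite{Yi26} proved that the relevant Grassmannians of Banach--Colmez spaces are perfectoid, and deduced that $\cJ^i$ vanishes for $i>n+k-2$ on inductions from the parabolic of type $(n-k,k)$. These methods do not apply to supersingular representations. For general $\rho$, Hansen and Mann \cite{HM22} proved $\dim\cJ^i(\rho)\leq\dim\rho+2n-2$, where $\dim$ is the Gelfand--Kirillov dimension. This estimate does not single out the middle degree. Our main result does.

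\begin{thmx}[Theorem \ref{thm-main}]\label{A}
For every admissible $\rho$ and every $1\leq j\leq n-1$,
\[
\dim\cJ^{\,n-1\pm j}(\rho)\leq \nu\bigl(n(n-1-j)+1\bigr).
\]
\end{thmx}

The bound is independent of $\rho$. Since $\dim D^\times=\nu n^2$, it says that the cohomology at distance $j$ from the middle has codimension at least $\nu(n(j+1)-1)$. In particular $\cJ^{n-1}$ is exact modulo representations of codimension at least $\nu(2n-1)$. We show that the bound is attained for $j\geq n-2$, hence in every degree when $n\leq3$. We expect, but do not prove, that it is always attained.

Theorem \ref{A} has a geometric source. The characters of the additive group $\OO_D$ form an absolute Banach--Colmez space, whose points are Higgs fields $\theta:\OO(1/n)\to\OO(1/n)\otimes\omega$ on the Fargues--Fontaine curve. Here $\omega$ is a line bundle of degree $\nu$. Small open subgroups of $D^\times$ are nearly abelian, and this lets us attach such Higgs fields to any admissible representation (Definition \ref{defn-char}). We call them its \emph{characteristic points}.

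\begin{thmx}[Theorem \ref{thm-support}]\label{B}
Let $i<n-1$. A characteristic point of $\cJ^i(\rho)$ has an eigenspace of dimension at least $n-i$ at every closed point of the curve.
\end{thmx}

Two facts combine to prove this. The part of the cohomology on which a small subgroup acts through $\theta$ is concentrated near the eigenvectors of $\theta$ in $\PP^{n-1}$. On the other hand, a Lefschetz theorem detects $\cJ^i(\rho)$ near any linear subspace of dimension $i$. So the eigenvectors meet every such subspace. We then count parameters.

\begin{thmx}[Theorem \ref{thm-count}]\label{C}
A Higgs field with an eigenspace of dimension at least $b\geq2$ at every closed point depends on at most $\nu(n(n-b)+1)$ parameters.
\end{thmx}

This settles the degrees below the middle. To pass to the upper degrees by duality we need the inequality $\dim\cJ^i(\rho)\leq\dim\rho$, conjectured in \cite[\S1.4]{HM22}. We include a proof (Theorem \ref{thm-growth}).

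\begin{rem*}[Related work]
Theorem \ref{B} is modelled on the generic vanishing theorem of Green--Lazarsfeld \cite{GL87}, and Theorem \ref{A} is a local statement in the spirit of the codimension conjecture of Calegari--Emerton \cite{CE12}. The exponent $ni+1$ is the one found by Marshall--Shin \cite{MS18}, using endoscopic classification, for Betti numbers of $U(n-1,1)$ Shimura varieties. Proposition \ref{prop-phase} is an integral counterpart of the geometric Sen theory of Pan and Rodr\'iguez Camargo \cite{Pan22,RC23}. Higgs bundles on the Fargues--Fontaine curve were introduced by Fong \cite{Fon26}. The count behind Theorem \ref{C} is in the style of Laumon \cite{Lau88} and Ellingsrud--Lehn \cite{EL99}.
\end{rem*}

\subsection*{Outline of the article}
\S1 describes the Lubin--Tate tower by linear equations and constructs translations on its quotients. \S2 defines characteristic points and proves Theorem \ref{C}. \S3 proves the Lefschetz theorem. \S4 proves the concentration statement and Theorem \ref{B}. \S5 bounds the growth of invariants. \S6 proves Theorem \ref{A} and gives applications and examples.

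\subsection*{Notation and conventions}
Put $d=n-1$, $r=\nu n^2$, $\PP=\PP^d$ and $G=\GL_n(K)$, and let $\pi$ be a uniformizer of $K$. Put
\[
G^\circ=\{g:|\det g|=1\},\qquad G_0=\GL_n(\OO_K),
\]
and for $m\geq2$ put $G_m=1+p^mM_n(\OO_K)$ and $H_m=1+p^m\OO_D$. Representations are smooth over $\Fp$. For an admissible $H_2$-representation $\tau\neq0$, one has $\dim_{\Fp}\tau^{H_m}\asymp p^{m\dim\tau}$, and $\dim\tau$ is the Krull dimension of the graded module of $\tau^\vee$. The same holds for $G_2$.

The field $C\supset\breve K$ is algebraically closed and spherically complete with value group $\mathbb R_{>0}$. We identify $\OO^+/p$ with $\OO^{\flat+}/p^\flat$ and often write $p$ for $p^\flat$. Statements about $\OO^+/p$-cohomology are meant up to almost isomorphism. The letter $\eps$ denotes a small positive element of $\Z[1/p]$. We write $\TT^d$ for the torus $\{|z_i|=1\}$, whose toric tower has group $\Gamma=\Z_p^d$. A closed polydisc is embedded in $\TT^d$ by an affine change of coordinates. Finally $\zeta=(1,\zeta_p,\dots)\in C^\flat$.

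\section{The Lubin--Tate tower}

This section recalls Scholze's functor and records the two elementary estimates used later.

\subsection{Scholze's functor}
Let $x$ be the point defined by $C$ on the Fargues--Fontaine curve of $C^\flat$ over $K$, and let $t_x\in H^0(\OO(1))$ vanish at $x$. Put $E=\OO(1/n)$, so that $D=\End E$, and put $\bB=\BC(E)^n=\BC(\mathcal Hom(\OO^n,E))$. A point $u\in\bB$ has a value $u(x)$, which is an $n\times n$ matrix. By \cite[\S\S6--7]{SW13},
\[
\cM=\{u\in\bB:\det u\in\OO_K^\times t_x\}
\]
is the height zero part of the infinite-level Lubin--Tate space. The groups $G^\circ$ and $\OO_D^\times$ act by $u\mapsto ug^{-1}$ and $u\mapsto hu$.

On $\cM$ the matrix $u(x)$ has rank $d$. Write its adjugate as $\ell z$, where the column $\ell$ spans the kernel of $u(x)$ and the row $z$ cuts out the image. Then $z:\cM\to\PP$ is a $G^\circ$-torsor, and $\ell$ is an $\OO_D^\times$-torsor over Drinfeld's space $\Omega$. We normalize the first coordinate of $\ell$ to be $1$.

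A rational subset $U$ of a polydisc in $\PP$ is \emph{small} if it lifts to $\cM/G_0$. Small affinoids cover $\PP$. For small $U$, let $\wt U\subset\cM$ be the corresponding $G_0$-torsor and put $\cA_U=R\Gamma(\wt U,\OO^+/p)$.

Fix an admissible $\rho$ and put $\cF=\cF_\rho\otimes\OO^+/p$. A quasicompact open $U\subset\PP$ is $H_m$-stable for large $m$, and we put $R\Gamma_m(U)=R\Gamma([U/H_m],\cF)$. For small $U$ this is $R\Gamma(G_0\times H_m,\rho\otimes\cA_U)$. By \cite[Theorems 1.1 and 3.2]{Sch18}, the representations $\cJ^i(\rho)$ do not depend on $C$, and
\begin{equation}\label{eq-prim}
R\Gamma_m(\PP)=R\Gamma(H_m,\cJ(\rho))\otimes\OO_C/p .
\end{equation}

\subsection{Translations}
The group $\bB$ is a perfectoid open polydisc. Fix a closed polydisc $\bB^+\subset\bB$ around $0$ with all radii equal. It is a subgroup stable under $\OO_D$ and $M_n(\OO_K)$.

For $\ell\in\Omega$, the map $w\mapsto w(x)\ell$ from $\bB$ to $\mathbb A^n$ is surjective. Its kernel is $Du$, for any $u\in\cM$ above $\ell$. Indeed, the modification of $\OO^n$ along $\ell$ is isomorphic to $E$, and $H^1(\mathcal End\,E)=0$. As $\ell$ varies, this map is a torsor under a $\Qp$-local system, so it is open. By quasicompactness, if $u$ ranges over a quasicompact open subset of $\cM$, there is a constant $c_0$ with
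\begin{equation}\label{eq-open}
\{w(x)\ell:w\in\bB^+\}\supset p^{c_0}(\OO^+)^n,\qquad Du\cap p^{c_0}\bB^+\subset\OO_Du,\qquad u\in p^{-c_0}\bB^+ .
\end{equation}
The values $w(x)$ for $w\in\bB^+$ are bounded.

\begin{lem}\label{lem-flow}
Let $U$ be small and put $Z_m=\wt U/H_m$. There are constants $c,c'$ such that the following hold for large $m$. Let $\BB_m$ be the polydisc of columns $b=(0,b_2,\dots,b_n)$ with $|b_i|\leq|p|^{m+c}$.
\begin{enumerate}[label=(\roman*)]
\item There is a morphism $a:\BB_m\times Z_m\to Z_m$ with $a(0,u)=u$. It sends $(b,u)$ to the class of any $u+w$ with $w\in p^{m+c_0}\bB^+$ and $(u+w)(x)(\ell+b)=0$.
\item If $e\geq0$ and $g\in G_{m+c'+e}$, then $gu=a(b_g(u),u)$ for a morphism $b_g:Z_m\to p^e\BB_m$.
\item The cover $\wt U/G_m\to U$ splits over every polydisc of radius $|p|^{m+c}$ centred at a geometric point.
\end{enumerate}
\end{lem}
\begin{proof}
Apply \eqref{eq-open} on a quasicompact open containing $\wt U$ and lying over the nearby points $\ell+b$. The equation in (i) reads $w(x)(\ell+b)=-u(x)b$. For suitable $c$, the first inclusion gives a solution $w\in p^{m+c_0}\bB^+$ locally for the $v$-topology. By quasicompactness $u+w\in\wt U$ once $m$ is large. The second inclusion shows that two solutions give the same $H_m$-orbit. This orbit depends only on the orbit of $u$, since $\bB^+$ is $\OO_D$-stable. This proves (i).

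For (ii), the difference $gu-u=u(g^{-1}-1)$ is one of the allowed $w$. For (iii), repeat the proof of (i) with the equation $z\,u(x)=0$. The map $w\mapsto z\,w(x)$ is surjective with kernel $uM_n(K)$.
\end{proof}

\begin{lem}\label{lem-AR}
Let $\tau$ be an admissible $H_2$-representation. There is $c$ such that $H^q(H_m,\tau)\to H^q(H_{m+c},\tau)$ is zero for all $q>0$ and $m\geq2$. The same holds for $G_2$.
\end{lem}
\begin{proof}
Let $\Lambda=\Fp[[H_2]]$, with maximal ideal $\fm$, and let $I_m$ be the kernel of $\Lambda\to\Fp[H_2/H_m]$. Then $\fm^{rp^{m-2}}\subset I_m\subset\fm^{p^{m-2}}$. The dual of $H^q(H_m,\tau)$ is $(N\cap FI_m)/NI_m$, where $N\subset F$ is the $q$-th syzygy in a finite free resolution of $\tau^\vee$. The Artin--Rees lemma gives $N\cap FI_{m+c}\subset NI_m$.
\end{proof}

\section{Higgs fields}

Here we attach Higgs fields to an admissible representation, and bound the number of parameters of a Higgs field in terms of its eigenspaces.

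\subsection{Characteristic points}
Fix a $\Z_p$-basis $\xi_1,\dots,\xi_r$ of $\OO_D$ and put $T_{i,m}=\exp(p^m\xi_i)-1\in\Lambda$. Then $T_{i,m+1}=T_{i,m}^p$, and $\gr\Lambda$ is the polynomial ring on the $T_{i,2}$. Let $P=\Fp[T_1^{1/p^\infty},\dots,T_r^{1/p^\infty}]$. For $f\in P$ and large $m$, define $f_m\in\Lambda$ by substituting $T_{i,m-J}$ for $T_i^{1/p^J}$. Since $[H_m,H_m]\subset H_{2m}$, the order of the factors is irrelevant modulo $\fm^{Np^m}$, for fixed $N$ and large $m$.

Let $F$ be a complete algebraically closed nonarchimedean field over $\overline{\mathbb F}_p$, and let $X_F$ be its Fargues--Fontaine curve over $K$. On the curve over $\Qp$ one has $H^0(\OO(1))=1+\fm_F$. Let $\omega$ be the pullback of this $\OO(1)$ to $X_F$. It has degree $\nu$, and $H^0(\omega)=K\otimes_{\Qp}(1+\fm_F)$.

A point $s\in\fm_F^r$ defines a $\Qp$-linear map $\psi_s:D\to1+\fm_F$ by $\xi_i\mapsto1+s_i$. As $\mathcal End\,E=D\otimes_K\OO$, there is a unique \emph{Higgs field} $\theta_s:E\to E\otimes\omega$ with
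\[
\psi_s(\xi)=\Tr_{K/\Qp}\tr(\theta_s\xi).
\]
Note that $\theta_{s^p}=p\,\theta_s$.

\begin{defn}\label{defn-char}
Let $\tau$ be an admissible $H_2$-representation. We call $s$, or $\theta_s$, a \emph{characteristic point} of $\tau$ if the following holds. Whenever $a\geq0$ and $f\in P$ are such that $f_m$ kills $\tau^{H_{m+a}}$ for all large $m$, we have $|f(s)|\leq\max_i|s_i|^{p^a}$.
\end{defn}

\begin{lem}\label{lem-point}
If $\dim\tau=\delta\geq1$, then after renumbering the $\xi_i$ there is a characteristic point $s$ such that $|s_1|=\max|s_i|>0$ and the residues of $s_2/s_1,\dots,s_\delta/s_1$ are algebraically independent over $\Fp$.
\end{lem}
\begin{proof}
Let $M=\tau^\vee$, a right $\Lambda$-module with the $\fm$-adic filtration. Renumber so that the polynomials in $T_{1,2},\dots,T_{\delta,2}$ act faithfully on $\gr M$. Take limits in $m$ along a nonprincipal ultrafilter and put
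\[
v(f)=\lim_m\,p^{2-m}\sup\{e:Mf_m\subset M\fm^e\}.
\]
Clearly $v(f+g)\geq\min(v(f),v(g))$. We claim that $v(fg)\geq v(f)+v(g)$. Let $\fm'$ be the maximal ideal of $\Fp[[H_{m-J}]]$. Then $\fm^e\subset\Lambda\fm'^{\,e'}$ with $e'=\lfloor e/p^{m-J-2}\rfloor-r$. Moreover $g_m$ commutes with $\fm'$ modulo $\fm^{Np^m}$ for any fixed $N$. So the claim holds up to an error $O(p^{-J})$, and $J$ is arbitrary.

Thus $v$ is a pseudovaluation with $v(T_i)\geq1$. On the subring generated by the roots of $T_1,\dots,T_\delta$ it is the order of vanishing at the origin, because $\gr M$ is generated in degree zero. Bergman's theorem \cite{Ber71} says that a real pseudovaluation which is additive on a multiplicative subset lies below a valuation agreeing with it on that subset. Applied to the nonzero elements of this subring, it gives a valuation $w\geq v$ on $P$, that is, a point $s$.

If $f_m$ kills $\tau^{H_{m+a}}$, then $Mf_m\subset MI_{m+a}$. So $w(f)\geq v(f)\geq p^a$, and $s$ is a characteristic point.
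\end{proof}

\subsection{Fields of definition}
Until the end of this section, all fields are complete and algebraically closed, and contain a fixed perfectoid field $F_0$ of this kind. Define $\ab(F'/F)$ as the rational rank of $|F'^\times|/|F^\times|$ plus the residual transcendence degree. It is additive in towers and invariant under tilting. Adjoining one element raises it by at most $1$. We refer to the increase of $\ab$ as the \emph{cost} of an extension.

\begin{lem}\label{lem-cost}
Let $\cG$ on $X_F$ be the sum of a torsion sheaf and a bundle with slopes $\geq0$.
\begin{enumerate}[label=(\roman*)]
\item Any section of $\cG$ over an extension of $F$ is defined over a subextension of cost at most $\deg\cG$.
\item There is an extension $F'$ of cost $\deg\cG$ and a section over $F'$ all of whose fields of definition over $F$ contain $F'$. Such a \emph{generic} section can be taken arbitrarily close to a given section over $F$.
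\end{enumerate}
\end{lem}
\begin{proof}
By the classification of bundles \cite{FF18}, $\cG$ contains a trivial bundle with torsion quotient of length $\deg\cG$. Over any field, $H^0(\OO)=K$ and $H^1(\OO)=0$. So a section has the same fields of definition as its image in the quotient, and we may assume $\cG=B^+_{\rm dR}/t^k$.

The leading coefficient of a section lies in the untilt of every field of definition. Adjoining it costs at most $1$, and exactly $1$ if it is chosen as a Gauss point. Subtract a lift defined over the new field and continue. For the last assertion, multiply a generic section by a high power of $\pi$ and add the given one.
\end{proof}

\subsection{Counting parameters}
\begin{thm}\label{thm-count}
Suppose that $\theta=\theta_s$ has an eigenspace of dimension at least $b\geq2$ at every closed point. Let $F_\theta$ be the field generated by $F_0$ and the $s_i$. Then
\[
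\ab(F_\theta/F_0)\leq\nu(n(n-b)+1).
\]
\end{thm}
\begin{proof}
The condition on eigenspaces is Zariski closed, so it holds at the generic point. Increasing $b$, let $m_1,\dots,m_b$ be the invariant factors of $\theta$ there, with $m_{i+1}\mid m_i$. Put $n_i=\deg m_i$ and $t_i=n_i-n_{i+1}$. View $E$ as a module over $\cS=\operatorname{Sym}\omega^{-1}$. The algebra $\cS_i=\cS/m_i$ has rank $n_i$ and degree $-q_i$, where $q_i=\nu n_i(n_i-1)/2$.

We add generic rigidifying data to $\theta$, and then rebuild everything from $F_0$ while keeping track of the cost.

\emph{Step 1: rigidification.} Choose maps $v_j:\cL_j=\OO(-a_j)\to E$, for $1\leq j\leq N$ and $a_j\geq0$, such that:
\begin{itemize}
\item the $\theta^kv_i$ with $i\leq b$ and $k<n_i$ form a basis of the generic fibre;
\item the $v_j$ with $j>b$ generate $E$;
\item $a_j\geq a_i+\nu n$ whenever $i\leq b$ and $j>i$.
\end{itemize}
These conditions on $v$ are open, so we may take $v$ generic over $F_\theta$. Put $E_1=E$ and $E_i'=E_i/\cS v_i$, and let $E_{i+1}$ be $E_i'$ modulo its torsion, whose length we call $w_i$. Then $\cS v_i\subset E_i$ is isomorphic to $\cS_i\otimes\cL_i$, and $E_{b+1}=0$. Put $\cG_i=\bigoplus_{j\geq i}\cL_j$ and $h_i=\deg\mathcal Hom(\cG_i,E_i)$.

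Split the torsion of each $E'_i$ into summands $\cT$ supported at a single point $(y,\lambda)$ of $\operatorname{Spec}\cS$, with $y\in X_F$. For each $\cT$ choose a generic $\OO$-linear isomorphism with a standard module $\bigoplus B^+_{\rm dR}/t^k$. Let $\kappa$ be the sum of the lengths of the $\End_\OO\cT$. The smallest field $F$ over which all these data are defined satisfies
\begin{equation}\label{eq-lower}
\ab(F/F_0)=\ab(F_\theta/F_0)+h_1+\kappa .
\end{equation}

\emph{Step 2: reconstruction.} The $k$-th coefficient of $m_i/m_{i+1}$ is a section of $\omega^k$. So the $m_i$ together cost at most $\nu\sum t_i(t_i+1)/2$. By descending induction on $i$, we now make the kernel $\cK_i$ of $\cS\otimes\cG_i\to E_i$ defined over our field.

Suppose this is done for $\cK_{i+1}$. Since $E_{i+1}$ is $\OO$-torsion free, it has projective dimension at most $1$ over $\cS$. So $\cK_{i+1}$ is locally free over $\cS$ of rank $N-i$. The quotient $E'_i$ of $\cS\otimes\cG_{i+1}$ is given by surjections $\cK_{i+1}\to\cT$. For each $\cT$:
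\begin{itemize}
\item the point $y$ costs at most $1$, and $\lambda$ costs nothing, being a root of $m_i$;
\item the nilpotent endomorphism $\theta-\lambda$ costs at most $\deg\End_\OO\cT-1$, since its trace on the fibre at $y$ vanishes;
\item the images of a local basis of $\cK_{i+1}$ cost at most $(N-i)\deg\cT$.
\end{itemize}
Thus $E'_i$ costs at most $(N-i)w_i$ plus its share of $\kappa$.

Let $\cK'$ be the kernel of $\cS_i\otimes\cG_{i+1}\to E_i'$. The quotient $E_i$ is determined by an $\cS_i$-linear map $\cK'\to\cS_i\otimes\cL_i$. Since $\cS_i^\vee\cong\cS_i\otimes\omega^{n_i-1}$, this is a section of $\cK'^\vee\otimes\omega^{1-n_i}\otimes\cL_i$. That bundle is generically generated by $(\cS_i\otimes\cG_{i+1})^\vee\otimes\omega^{1-n_i}\otimes\cL_i$, so its slopes are $\geq0$. Using
\[
\deg E_i'=\deg E_i+q_i+n_ia_i=\deg E_{i+1}+w_i ,
\]
one computes its degree to be
\[
q_i+\nu(n_i-1)\rk E_{i+1}+h_i-h_{i+1}-(N-i)w_i .
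\]

At the end $\cK_1$ is defined over a subfield $F'\subset F$. The quotient by $\cK_1$ over $F'$ is isomorphic to $E$, and all automorphisms of $E$ are defined over $F_0$. So all the data of Step 1 are defined over $F'$, and $F'=F$. Add up the costs and compare with \eqref{eq-lower}:
\begin{align*}
\tfrac2\nu\ab(F_\theta/F_0)&\leq\sum_it_i(t_i+1)+\sum_i(n_i-1)(n_i+2\rk E_{i+1})\\
&=n^2+\sum_it_i(t_i+1-i^2).
\end{align*}

\emph{Step 3: optimization.} We have $t_b\geq1$ and $\sum it_i=n$. Put $t'=\sum_{i\geq2}t_i-1$. Then $t_1+t'\leq n-b$ and $\sum_{i\geq2}i^2t_i\geq b^2+4t'$. So the last expression is at most
\[
n^2+t_1^2+(t'+1)(t'+2)-b^2-4t'\leq n^2+(n-b)^2+2-b^2=2(n(n-b)+1).\qedhere
\]
\end{proof}

\section{A Lefschetz theorem}

We show that cohomology in degree $i<d$ is detected near any linear subspace of dimension $i$. The difficulty is that $\cF_\rho$ has noncompact monodromy on large polydiscs. We get around this with a function of trace almost $1$.

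\subsection{Finite local systems}
\begin{lem}\label{lem-stein}
Let $Y$ be \'etale over $\TT^d$, let $Y_\infty$ be the pullback of the toric tower, and let $\mathbb L$ be a finite $\Fp$-local system on $Y$.
\begin{enumerate}[label=(\roman*)]
\item If $Y$ is affinoid, then $H^q(Y_\infty,\mathbb L\otimes\OO^+/p)=0$ for $q>0$. Hence $\OO(Y_\infty)$ is a perfectoid ring, and $H^q(Y,\mathbb L\otimes\OO^+/p)=0$ for $q>d$.
\item If $Y$ is Stein, then $H^q_c(Y,\mathbb L\otimes\OO^+/p)=0$ for $q<d$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) By \cite[Proposition 1.7.1]{Hub96}, $Y$ is cut out in the product of $\TT^d$ and a unit $N$-polydisc by $f_1,\dots,f_N$ with invertible Jacobian. By Newton's method, for small $\eta$ the rational subset $\{|f_j|=\eta\text{ for all }j\}$ is isomorphic to $Y\times\TT^N$ over $\TT^d$. So $Y_\infty\times\TT^N$ has an affinoid perfectoid $\Z_p^N$-cover, and has no cohomology above degree $N$. Now $R\Gamma(\TT^N,\OO^+/p)$ has $\OO_C/p[-N]$ as a summand, and the K\"unneth formula gives the first claim. The other two follow.

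(ii) A smooth space of dimension $d$ has dualizing complex $\OO^+/p(d)[2d]$ \cite[\S1.2]{Man22}. Exhaust $Y$ by Stein opens $Y_k$, with an affinoid between $Y_k$ and $Y_{k+1}$. The dual of $H^q_c(Y_k)\to H^q_c(Y_{k+1})$ factors through $H^{2d-q}$ of that affinoid, with coefficients in $\mathbb L^\vee\otimes\OO^+/p$. This vanishes by (i).
\end{proof}

\subsection{A function of trace almost one}
\begin{lem}\label{lem-trace}
Let $U\subset\PP$ be a closed polydisc and $\eps>0$. There are a finite layer $U'$ of the toric tower over $U$ and compact open subgroups $Q_1,\dots,Q_J\subset G^\circ$ with the following property. For the \'etale map
\[
q:\bigsqcup_j(\cM/Q_j)\times_\PP U'\to U',
\]
some global section of $q_!\OO^+/p$ has trace $p^\eps$.
\end{lem}
\begin{proof}
Let $z_0$ be a homogeneous coordinate not vanishing on $U$, and put $e(u)=\ell z_0$. This is a column of the adjugate of $u(x)$, so $e(gu)=\det(g)^{-1}ge(u)$. Each point $u$ over $U$ defines a norm $\|\lambda\|_u=|\lambda e(u)|$ on rows $\lambda\in K^n$. We have $\|\lambda\|_{gu}=\|\lambda g\|_u$ for $g\in G^\circ$.

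Fix $u_0$. Let $Q\subset G^\circ$ be the stabilizer of $\|\cdot\|_{u_0}$, and let $\lambda_1,\dots,\lambda_n$ be an orthogonal basis for this norm. Put
\[
w(u)=\int_Q\sum_i\log\|\lambda_ik\|_u\,dk .
\]
This is a continuous function on the Berkovich space of $(\cM/Q)\times_\PP U$. The set $\lambda_iQ$ is open, so $w(gu)\geq\log\|g\|-O(1)$, locally uniformly in $u$. Thus $w$ is proper and bounded below.

Hadamard's inequality gives $w(gu_0)\geq w(u_0)$. If equality holds, then every basis $(\lambda_ik)_i$ is orthogonal for $\|\cdot\|_{gu_0}$. So this norm lies in every apartment through $\|\cdot\|_{u_0}$, hence in the closure of its facet. A closed chamber is a strict fundamental domain for $G^\circ$, so $g\in Q$.

By properness and continuity, there is a quasicompact neighbourhood of $z(u_0)$ in $U$ over which $w$ has a unique minimum on each geometric fibre. Finitely many such neighbourhoods $U_j$, with groups $Q_j$ and functions $w_j$, cover $U$.

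Fix $j$ and drop it from the notation. Let $Y$ be an affinoid in $(\cM/Q)\times_\PP U$. On the preimage of $Y$ in $\cM$, approximate $\prod_i(\lambda_ie)^{-1}$ by a unit of finite level, and take its norm down to $Y$. We get a unit of absolute value $\exp(-Ap^bw)$, where $A$ is the prime-to-$p$ part of the order of $Q$. By Lemma \ref{lem-stein}(i) and the approximation lemma \cite[Corollary 6.7]{Sch12}, for every $a$ there is a function $f$ on $Y_\infty$ with
\[
|f|=\exp\bigl(-Ap^{-a}(w-\min w)\bigr).
\]
Choose $a$ so large that the right side is at least $|p|^{\eps'}$ at the fibrewise minima over $U_j$, where $\eps'=\eps/(J+2)$. Then choose $Y$ to contain, in its interior relative to $U$, the compact set where the right side is at least $|p|$. Modulo $p$, the function $f$ extends by zero to a section $f_j$ of $q_!\OO^+/p$ over $U_\infty$.

Over $U_j$ one term dominates the trace $h_j$ of $f_j$, so $|h_j|\geq|p|^{\eps'}$ there. Hence $p^{\eps'}$ kills the homology sheaves of the Koszul complex of $h_1,\dots,h_J$ on the affinoid perfectoid $U_\infty$. Taking global sections gives $p^\eps=\sum b_jh_j$ in $\OO^+(U_\infty)/p$. The section $(b_jf_j)_j$ descends to a finite layer.
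\end{proof}

\begin{prop}\label{prop-lef}
Let $L\subset\PP$ be a linear subspace of dimension $i<d$, given by $z_1=\dots=z_{d-i}=0$. For $0<\eta<1$ put
\[
\cT_\eta=\{\max_{j\leq d-i}|z_j|\leq\eta\max_j|z_j|\}.
\]
Then $H^i_m(\PP)\to H^i_m(\cT_\eta)$ is injective for large $m$.
\end{prop}
\begin{proof}
Let $V$ be a Stein open subset of a closed polydisc $U$, and let $V'$ be its preimage in the cover $U'$ of Lemma \ref{lem-trace}. On $V'$, multiplication by $p^\eps$ on $\cF$ factors through $q_!q^*\cF$. The space $q^{-1}V'$ is Stein, and on it $\cF_\rho$ is a union of finite local systems. So $p^\eps$ kills $H^k_c(V',\cF)$ for $k<d$, by Lemma \ref{lem-stein}(ii). The Hochschild--Serre spectral sequence shows that $p^{d\eps}$ kills $H^k_c(V,\cF)$. As $\eps$ is arbitrary, $R\Gamma_c(V,\cF)$ lies in degrees $\geq d$.

Take $\eta'<\eta$. The complement $W$ of the closure of $\cT_{\eta'}$ is a union of $d-i$ open polydiscs, whose intersections are Stein. So $R\Gamma_c(W,\cF)$ lies in degrees $\geq i+1$, and so does its $H_m$-cohomology. Therefore $H^i_m(\PP)$ injects into the cohomology of the closure of $\cT_{\eta'}$. This map factors through $H^i_m(\cT_\eta)$.
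\end{proof}

\section{Stationary phase}

In this section we produce operators that kill the cohomology of an open set containing no eigenvectors of a family of Higgs fields. Theorem \ref{B} follows.

\subsection{Line bundles on a disc}
Work on the curve over $\Qp$, and let $x_0$ be the image of $x$. Taking polar parts makes $\BC(\OO(1)(x_0))\to\mathbb A^1$ a torsor under $\BC(\OO(1))=1+\OO^{\flat\circ\circ}$. This group acts on $\OO^{\flat+}/p$ by multiplication. Let $\cL_\lambda$ be the pullback of the associated line bundle along $b\mapsto\lambda b$.

\begin{lem}\label{lem-disc}
For every $\eps$ there is $R$ with the following property. For every complete algebraically closed $C'/C$ and every $\lambda\in C'$ with $|\lambda|\geq R$, the element $p^\eps$ kills $R\Gamma(\{|b|\leq1\},\cL_\lambda)$.
\end{lem}
\begin{proof}
Fix $\varpi\in C^\flat$ with $|p|^{p/(p-1)}<|\varpi|<|p|^{1/(p-1)}$. Rescaling, we may use the disc of radius $|\varpi|$. Its Kummer cover, given by the roots of $\exp b$, tilts to $\{X=1+\varpi y:|y|\leq1\}$. The generator $\gamma$ of its group acts by $X\mapsto\zeta X$.

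Choose $\psi\in1+\fm_{C'^\flat}$ with $\log\psi^\sharp=\lambda$. Multiplication by $\log[\psi]/\log[\zeta]$ maps $\OO(1)$ to $\OO(1)(x_0)$. It shows that $\cL_\lambda$ is the pushout of the Kummer torsor along $\gamma\mapsto\psi$, once polar parts are suitably normalized. So the cohomology is computed by $\psi^{\pm1}\gamma-1$ acting on $A/p$, where $A=\OO_{C'^\flat}\langle y^{1/p^\infty}\rangle$. The sign plays no role, and we take it to be $+$.

For $j\geq0$, the $\gamma$-stable lattice
\[
A'=\widehat\bigoplus_{a\in\Z[1/p]\cap[0,p^{-j})}\OO_{C'^\flat}\langle y^{1/p^j}\rangle X^a
\]
satisfies $\varpi^{1/p^j}A\subset A'\subset A$. On its $a$-th summand, $\psi\gamma-1$ is congruent to $\psi\zeta^a-1$ modulo $((\zeta-1)/\varpi)^{1/p^j}$. All the $\psi\zeta^a$ have logarithm $\lambda$, so $|\psi\zeta^a-1|\to1$ uniformly as $|\lambda|\to\infty$. Taking first $j$ and then $|\lambda|$ large, we see that $\psi\gamma-1$ has an inverse on $A[1/\varpi]$ of norm at most $|p|^{-\eps}$.
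\end{proof}

\subsection{Annihilators}
Let $\cD$ be the perfectoid polydisc over $C$ whose tilt is $\{|Y_i|\leq|p|^\eps,\ 1\leq i\leq r\}$. A point $Y\in\cD$ gives a Higgs field $\theta_Y$, and the entries of $\theta_Y(x)$ are functions on $\cD$.

For $g\in\OO_{C^\flat}[(Y/p^\eps)^{1/p^\infty}]$, let $\tilde g\in\OO_{C^\flat}[Y^{1/p^\infty}]$ be $p^{r\eps}$ times the sum of those terms of $g$ in which all exponents are less than $1$. For large $t$, we let $\tilde g$ act on $H_t$-cohomology by substituting $T_{i,t-J}$ for $Y_i^{1/p^J}$.

\begin{prop}\label{prop-phase}
There is a constant $A$, depending only on $n$ and $K$, with the following property. Let $\cT\subset\PP$ be a quasicompact open. Suppose that the row $z$ is not an eigenvector of $\theta_Y(x)$ at any point $(z,Y)$ of $\cT\times\{|g|\geq|p|\}$. Then $(p^\eps\tilde g)^A$ kills $H^q_t(\cT)$ for all $q\leq d$ and all large $t$.
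\end{prop}
\begin{proof}
Cover $\cT$ by finitely many small affinoids, and let $U$ be one of their intersections. We will fix a large $k$, take $m$ much larger than $k$, and put $t=m+k$.

Let $H_m$ act on $S=\OO^+(\cD)/p$ by letting $\exp(p^m\xi_i)$ act as $(1+Y_i^{1/p^k})^{-1}$. This makes sense for large $m$, because these units have finite order and $H_m/H_{2m}$ is abelian. We get a line bundle $\cL$ on $Z_m\times\cD$ whose cohomology is $R\Gamma(H_m,\cA_U\otimes S)$.

\emph{Step 1: reduction to polydiscs.} As $a(0,-)$ is the identity, this cohomology is a retract of $R\Gamma(\BB_m\times Z_m\times\cD,a^*\cL)$. We claim that $p^\eps g$ kills the cohomology of $a^*\cL$ on the fibre $\BB_m$ over each geometric point $(u,Y)$. The Leray spectral sequence then shows that $(p^\eps g)^{d+1}$ kills $H^*(H_m,\cA_U\otimes S)$. The claim is trivial when $|g(Y)|\leq|p|$, so assume $|g(Y)|\geq|p|$.

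\emph{Step 2: linearization.} Write $O(p^m)$ for an element bounded by a fixed multiple of $p^m$. The $H_m$-torsor over $\BB_m$ consists of points $u+w$ with $w=O(p^m)$ and
\[
w(x)\ell+u(x)b=-w(x)b .
\]
The right side is $O(p^{2m})$. By \eqref{eq-open}, we can change $w$ by $O(p^{2m})$ to get a solution of $w(x)\ell=-u(x)b$. The element $1+p^m\xi$ acts by $w\mapsto w+p^m\xi u+O(p^{2m})$. For large $m$ our character does not see these errors. So $a^*\cL$ is the pushout of the $D$-torsor $\{w(x)\ell=-u(x)b\}$ along $\xi\mapsto\psi_Y(-p^{-m-k}\xi)$.

The homomorphism
\[
\bB\to\BC(\OO(1)(x_0)),\qquad w\mapsto\Tr_{K/\Qp}\tr(\theta_Ywu^{-1}),
\]
sends $\xi u$ to $\psi_Y(\xi)$. Up to a factor of fixed absolute value, its polar part is
\[
\tr(\theta_Y(x)w(x)\ell z)=-z\,\theta_Y(x)u(x)b .
\]
The vectors $u(x)b$ span the hyperplane cut out by $z$. Since $z$ is not an eigenvector, this linear form in $b$ is nonzero. By quasicompactness its norm is bounded below independently of $(u,Y)$.

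After a linear change of coordinates identifying $\BB_m$ with the unit polydisc, $a^*\cL$ is therefore pulled back from $\cL_\lambda$ on one factor. Here $|\lambda|\geq\kappa|p|^{-k}$, with $\kappa>0$ independent of $m,k,u,Y$. For large $k$ the claim follows from Lemma \ref{lem-disc} and the K\"unneth formula.

\emph{Step 3: passage to level $t$.} Put $S'=S/(Y_1/p^\eps,\dots,Y_r/p^\eps)$. The Koszul resolution shows that a bounded power of $p^\eps g$ kills $H^*(H_m,\cA_U\otimes S')$. On $S'$ we have $\tilde g=p^{r\eps}g$.

Let $R=(\OO_C/p)[H_m/H_t]$. It maps to $S'$ by $T_{i,m}\mapsto Y_i^{1/p^k}$. Projecting onto the monomials with exponents in $p^{-k}\Z$ and multiplying by $p^{r\eps}$ gives an $R$-linear map $S'\to R$. The composite $R\to S'\to R$ is $p^{r\eps}$. For large $k$ we have $\tilde g\in R$. So by Shapiro's lemma, a bounded power of $p^\eps\tilde g$ kills
\[
H^*(H_m,\cA_U\otimes R)=H^*(H_t,\cA_U).
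\]
Finally apply $R\Gamma(G_0,\rho\otimes-)$ and the \v Cech spectral sequence. In degree $q\leq d$, each of these multiplies the exponent by at most $n$.
\end{proof}

\begin{thm}\label{thm-support}
Let $i<d$, and let $s\in\fm_F^r$ be a characteristic point of $\tau=\cJ^i(\rho)$. Then $\theta_s(x)$ has an eigenspace of dimension at least $n-i$ for every closed point $x\in X_F$.
\end{thm}
\begin{proof}
Enlarging $F$, we may take $C$ to be the untilt at $x$. Suppose all eigenspaces have dimension at most $d-i$. Then some linear subspace $L\subset\PP$ of dimension $i$ contains no eigenvector of $\theta_s(x)$.

Choose $a$ with $\max|s_j|^{p^a}\leq|p|$. Apply Lemma \ref{lem-AR} to the $\cJ^q(\rho)$ with $q<i$, and use \eqref{eq-prim}. We get $c$ such that, for all $m$, the space $\tau^{H_m}\otimes\OO_C/p$ lies in the image of $H^i_{m+c}(\PP)$. Put $Y_0=s^{p^{a+c}}$. Its Higgs field is a multiple of $\theta_s$, and $Y_0\in\cD$ for every $\eps<1/2$.

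The matrices having an eigenvector in $L$ form a Zariski closed set. So some function on $\cD$ vanishes on the corresponding locus $\Sigma\subset\cD$ but not at $Y_0$. By \cite[Corollary 6.7]{Sch12}, we can approximate it by a function on the tilt and take a $p$-power root. This gives a polynomial $g$ as above with
\[
|g|<|p|\ \text{ on }\Sigma,\qquad |g(Y_0)|\geq|p|^\eps .
\]
The terms of $g$ omitted from $\tilde g$ have size at most $|p|^{1-\eps}$ at $Y_0$. So $|\tilde g(Y_0)|\geq|p|^{(r+1)\eps}$.

By compactness, a thin enough tube $\cT_\eta$ around $L$ satisfies the hypothesis of Proposition \ref{prop-phase}. Put $\Phi=p^\eps(p^\eps\tilde g)^A$, and view it in $\OO_F/p\otimes P$ via $Y=T^{p^{a+c}}$. By Propositions \ref{prop-phase} and \ref{prop-lef}, $\Phi_m$ kills $\tau^{H_{m+a}}\otimes\OO_C/p$ for all large $m$.

Write $\Phi=\sum c_jf_j$, with $f_j\in P$ and with the $c_j\in\OO_F/p$ linearly independent over $\Fp$. Then each $(f_j)_m$ kills $\tau^{H_{m+a}}$, so $|f_j(s)|\leq|p|$. Hence $|\Phi(s)|\leq|p|$. But $|\Phi(s)|\geq|p|^{\eps+A(r+2)\eps}$, which is a contradiction for small $\eps$.
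\end{proof}

\section{Growth of invariants}

The purpose of this section is the following inequality. We compare $H_m$-invariants with $G_m$-invariants, and then bound the cohomology of finite local systems.

\begin{thm}\label{thm-growth}
For every admissible $\rho$ and every $i$, one has $\dim\cJ^i(\rho)\leq\dim\rho$.
\end{thm}

The \emph{width} of an $\OO_C$-module is the least $w$ such that every finitely generated submodule has $w$ generators. Width does not increase on passing to subquotients. A finitely presented $\OO_C/p$-module $X\cong\bigoplus\OO_C/p^{c_j}$ has \emph{length} $\sum c_j$. The width of $p^\eps X$ is at most this length divided by $\eps$.

\subsection{Finite local systems}
\begin{lem}\label{lem-count}
Let $X$ be an $\OO_C/p$-module of width $w$, on which $\Gamma$ acts through a finite quotient. Let $\chi$ range over the characters of $\Gamma/p^s\Gamma$, where $s\geq1$. Then $p^\eps\bigoplus_\chi H^*(\Gamma,X\otimes\chi)$ has width $O_{\eps,d}(s^dw)$.
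\end{lem}
\begin{proof}
We may assume that $X$ is finitely presented. Indeed, $X$ is a filtered colimit of finitely presented $\Gamma$-modules, each replaceable by a quotient of width at most $w$.

Lift the first generator $\gamma$ of $\Gamma$ to an endomorphism of $\OO_C^w\twoheadrightarrow X$, and triangularize it, with eigenvalues $\alpha_j$. For $\eta\in\mu_{p^s}$, the kernel and cokernel of $\gamma-\eta$ on $X$ have the same length. This length is at most $\sum_j\min(1,v(\alpha_j-\eta))$. For any $\alpha$,
\[
\sum_{\eta\in\mu_{p^s}}\min(1,v(\alpha-\eta))\leq1+\sum_{\eta\neq1}v(1-\eta)=1+s .
\]
So the sum $X'$ of all these kernels and cokernels has length at most $2(s+1)w$. Hence $p^\eps X'$ has width $O(sw/\eps)$, and $X'/p^\eps X'$ is killed by $p^\eps$. Apply induction on $d$ to $p^\eps X'$, and rescale $\eps$.
\end{proof}

\begin{prop}\label{prop-finite}
Let $U\subset U'$ be small affinoids with $\overline U\subset U'$. For large $m$ and every finite-dimensional representation $W$ of $G_0/G_m$, the image of
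\[
p^\eps H^q(U',\cF_W\otimes\OO^+/p)\to H^q(U,\cF_W\otimes\OO^+/p)
\]
has width $O_{\eps,U,U'}(m^d\dim W)$.
\end{prop}
\begin{proof}
The toric tower over $U'$ tilts to the perfection of a rational subset $U'^\flat$ of the rigid torus over $C^\flat$. The group $\Gamma$ acts by multiplying the coordinates $z_j$ by powers of $\zeta$. The cover $\wt U'/G_m$ gives a $\Gamma$-equivariant finite \'etale cover $Y\to U'^\flat$.

By Lemma \ref{lem-flow}(iii), this cover splits over all polydiscs of radius $|p|^{p^{m+c}}$. On these polydiscs, $p^{m+c}\Gamma$ preserves the splitting, since it comes from $U'$. Put
\[
N_s=\bigl(W\otimes\OO^+(Y)^{1/p^s}\bigr)^{G_0},
\]
and let $N$ be the completed union of the $N_s$. By almost purity, $R\Gamma(\Gamma,N/p)$ computes the cohomology of $U'$. Use the same notation over $U$.

In the coordinates $y_j=z_j^{1/p^s}$, the cover splits over polydiscs of radius $|p|^{p^{m+c-s}}$. The Cauchy estimates on these polydiscs have two consequences, as in Tate's construction of normalized traces.

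First, for $s\geq m+c$ the group $p^{s+1}\Gamma$ acts trivially on $N_s/p$.

Second, the projectors for the decomposition of $N_s[1/p^\flat]$ over $N_{s-1}[1/p^\flat]$ into multiples of monomials in $y$ are polynomials in the $y_j\partial_{y_j}$, of degree less than $p$ in each. So they have norm at most $|p|^{-dp^{m+c-s+1}}$. The product of these bounds over $s$ converges. Hence for $s=m+O_\eps(1)$, the map
\begin{equation}\label{eq-tate}
\bigoplus_{a\in(\Z[1/p]/p^{-s}\Z)^d}(N_s/p)z^a\to N/p
\end{equation}
has kernel and cokernel killed by $p^\eps$. Fix such an $s$.

Let $X$ be the image of $N_s(U')$ in $N_s(U)/p$. Since $U$ is relatively compact in $U'$, there is a finite surjection $t$ from $U'^\flat$ to the unit polydisc with $|t_j|\leq\eta<1$ on $U^\flat$. Fix $B$ with $\eta^B\leq|p|$. Suppose an integral function on a Frobenius root of $Y$ lies in the ideal $(t)^B$. The $k$-th coefficient of its characteristic polynomial over the polydisc is integral and vanishes to order $Bk$ at the origin. So the function is bounded by $|p|$ over $U^\flat$. Thus $X$ is a quotient of a lattice in $N_s(U')[1/p^\flat]/(t)^B$, and has width $O(p^{sd}\dim W)$.

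By \eqref{eq-tate}, up to a bounded power of $p^\eps$ our map factors through $\bigoplus_aH^q(\Gamma,X\otimes\chi_a)$, where $\chi_a$ is the character of $\Gamma$ on $z^a$. The element $p^\eps$ kills the terms with $a\notin p^{-s'}\Z^d$, for some $s'=s+O_\eps(1)$. Multiplication by $z^a$ gives $X\otimes\chi_a\cong X$ for $a\in p^{-s}\Z^d$. So $p^{sd}$ copies of the sum of the remaining terms make up the sum over all characters of $\Gamma/p^{s'}\Gamma$. Lemma \ref{lem-count} now gives the bound, after rescaling $\eps$.
\end{proof}

\subsection{Comparing the two filtrations}
\begin{lem}\label{lem-homotopy}
Let $U$ be small and $\eps>0$. There is $c$ such that for large $m$ and $g\in G_{m+c}$, the operator $p^\eps(g-1)$ kills $H^*(H_m,\cA_U)$.
\end{lem}
\begin{proof}
By Lemma \ref{lem-flow}(ii), given $e$ we can choose $c$ so that
\[
\TT\times Z_m\to Z_m,\qquad(y,u)\mapsto a\bigl((y-1)p^{-e}b_g(u),u\bigr)
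\]
is defined. It is the identity at $y=1$, and it is $g$ at $y=1+p^e$.

The complex $R\Gamma(\TT,\OO^+/p)$ is the sum over $\alpha\in\Z[1/p]$ of the complexes $[\zeta^\alpha-1:\OO_C/p\to\OO_C/p]\,y^\alpha$. For suitable $j$, multiplication by $p^\eps$ is null-homotopic on the summands with $\alpha\notin p^{-j}\Z$. On the other summands, evaluation at $1$ and at $1+p^e$ agree once $e$ is large. Conclude by the K\"unneth formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-growth}]
Put $\delta=\dim\rho$. Consider direct systems $(X_m)_{m\gg0}$ of $\OO_C/p$-modules. Call one \emph{moderate} if for every $\eps$ there is $c$ such that, for large $m$, the image of $p^\eps X_m$ in $X_{m+c}$ has width at most $m^cp^{m\delta}$. Call it \emph{negligible} if these images can be taken to be zero. Both conditions define Serre classes.

By \eqref{eq-prim} and Lemma \ref{lem-AR}, the system $H^i_m(\PP)$ agrees with $\cJ^i(\rho)^{H_m}\otimes\OO_C/p$ modulo negligible systems. So it suffices to show that $H^i_m(\PP)$ is moderate.

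Let $U$ be small, and let $\Delta_m=G_0\times_{G_0/G_m}G_0$ act on $\rho\boxtimes\cA_U$. The two projections of $\Delta_m$ give
\begin{align*}
R\Gamma(\Delta_m\times H_m,\rho\boxtimes\cA_U)&=R\Gamma\bigl(G_0,\rho\otimes R\Gamma(G_m\times H_m,\cA_U)\bigr)\\
&=R\Gamma\bigl(G_0\times H_m,R\Gamma(G_m,\rho)\otimes\cA_U\bigr).
\end{align*}
Restriction from $G_m$ to $G_{m+1}$ kills higher cohomology with trivial coefficients. So by Lemma \ref{lem-homotopy}, the first expression agrees with $R\Gamma_m(U)$ modulo negligible systems. By Lemma \ref{lem-AR}, the second agrees with
\[
R\Gamma\bigl(H_m,R\Gamma(U,\cF_{W_m}\otimes\OO^+/p)\bigr),\qquad W_m=\rho^{G_m}.
\]
These identifications commute with shrinking $U$.

We now use the shrinking lemma \cite[Lemma 5.4]{Sch13}, whose proof works for any Serre class. It says the following. Given a long enough chain of maps of first-quadrant spectral sequences, each with moderate image on a fixed page, the composite has moderate image on a given degree of the abutment.

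The functor $H^a(H_m,-)$ multiplies width by at most $2^r$. So Proposition \ref{prop-finite} and the shrinking lemma show that $H^q_m(U')\to H^q_m(U)$ has moderate image whenever $U'$ is small and $\overline U\subset U'$. Apply the shrinking lemma once more, to the \v Cech spectral sequences of a chain of strictly shrinking covers of $\PP$ by small affinoids. The identity of $H^i_m(\PP)$ then has moderate image.
\end{proof}

\section{The mod $p$ Jacquet--Langlands functor}

We now combine the previous sections with duality, and then discuss consequences and sharpness.

\subsection{Generic vanishing}
Let $\cS$ now denote Kohlhaase's derived smooth duality \cite{Koh17}, for $G$ or for $D^\times$. It is an involution on bounded admissible complexes. The representation $\cS^a(\sigma)$ has dimension at most $a$, and vanishes for $a>\dim\sigma$. Hansen and Mann \cite[Theorem 1.2]{HM22} prove
\[
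\cS\circ\cJ\cong\cJ\circ\cS\,[2d](d).
\]
Hence $\cJ^{d+j}(\rho)$ has a finite filtration by subquotients of the representations
\begin{equation}\label{eq-dual}
\cS^a\cJ^b\cS^c(\rho),\qquad a=b+c+j-d .
\end{equation}

\begin{thm}\label{thm-main}
For every admissible $\rho$ and $1\leq j\leq d$, one has $\dim\cJ^{d\pm j}(\rho)\leq\nu(n(d-j)+1)$.
\end{thm}
\begin{proof}
Let $i<d$, and suppose $\delta=\dim\cJ^i(\rho)\geq1$. Take the point $s$ of Lemma \ref{lem-point}. Enlarge $F$, and let $F_0\subset F$ be the completed algebraic closure of $\Fp((\varpi))$, where $|\varpi|\notin|s_1|^{\mathbb Q}$. Then $\ab(F_{\theta_s}/F_0)\geq\delta$. Theorems \ref{thm-support} and \ref{thm-count} give $\delta\leq\nu(ni+1)$. This is the bound in degree $d-j$.

Suppose that a term \eqref{eq-dual} is nonzero. By Theorem \ref{thm-growth},
\[
a\leq\dim\cJ^b\cS^c(\rho)\leq c ,
\]
so $b\leq d-j$. By the first paragraph, the term has dimension at most $a\leq\nu(nb+1)\leq\nu(n(d-j)+1)$.
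\end{proof}

\subsection{Applications}
The first application is a bound for torsion in the Drinfeld tower, far below the dimension $\nu n^2$ of its Galois group. Let $\Omega_m$ be the Drinfeld cover of level $H_m$, with all its components.

\begin{cor}
Let $\Pi\subset G$ be a torsion-free discrete cocompact subgroup. For $i<n-1$, the completed cohomology $\varinjlim_mH^i(\Pi\backslash\Omega_m,\Fp)$ has dimension at most $\nu(ni+1)$.
\end{cor}
\begin{proof}
By the isomorphism of the two towers, it equals $\cJ^i(C^\infty(\Pi\backslash G,\Fp))$.
\end{proof}

Hansen and Mann observed that Theorem \ref{thm-growth} controls the top degree. This removes the non-supersingularity hypothesis from \cite[Theorem E]{Yi26}.

\begin{cor}
If $\rho$ is admissible, irreducible and infinite-dimensional, then $\cJ^{2n-2}(\rho)=0$.
\end{cor}
\begin{proof}
For $j=d$, a nonzero term \eqref{eq-dual} has $b=0$ and $a=c=\dim\cJ^0\cS^c(\rho)$. The centre acts on $\rho$ through a finite quotient, and $\cJ^0$ takes $\mathrm{SL}_n(K)$-invariants \cite[Proposition 4.7]{Sch18}. So $\cJ^0\cS^c(\rho)$ is finite-dimensional, and $c=0$. But $\cS^0(\rho)=0$, since $\rho$ has no nonzero finite-dimensional quotient.
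\end{proof}

\subsection{Sharpness}
\begin{prop}
The bound of Theorem \ref{thm-main} is attained for $j=n-1$, and for $j=n-2$ when $n\geq3$.
\end{prop}
\begin{proof}
Let $\sigma=C^\infty(K^\times/\pi^\Z,\Fp)$, which has dimension $\nu$. For $\rho=\sigma\circ\det$, both $\cJ^0(\rho)$ and $\cJ^{2d}(\rho)$ are $\sigma$ composed with the reduced norm. This settles $j=n-1$.

For $j=n-2$, let $\rho$ be induced from the representation $\sigma\boxtimes(\sigma\circ\det)$ of $\GL_1(K)\times\GL_{n-1}(K)$. By \cite[Theorem 5.2]{HM22}, $\cJ(\rho)$ is a cohomology complex on the Grassmannian $(\BC(E)\setminus0)/K^\times$ of \cite{Yi26}. This gives a spectral sequence
\[
H^a(W,\Fp)\otimes H^b(\PP^{n-2},\Fp)\otimes\sigma\Rightarrow\cJ^{a+b}(\rho),\qquad W=(\BC(E)\setminus0)/\pi^\Z .
\]
It degenerates, since $b$ is even and $a\leq2$. So $H^1(W,\Fp)\otimes\sigma$ is a subquotient of both $\cJ^1(\rho)$ and $\cJ^{2n-3}(\rho)$.

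The space $\BC(E)\setminus0$ is a punctured perfectoid disc. Its coordinate $X$ can be chosen so that $\pi$ acts by a power of Frobenius and $H_m$ fixes $X$ modulo $X^{p^{\nu nm}}$. Consider the Artin--Schreier classes of the $X^{-e}$, with $p\nmid e$ and $0<e<p^{\nu nm}-1$. They are linearly independent, and are fixed by $\pi$ and by $H_m$. The $\pi$-invariant classes form a quotient of $H^1(W,\Fp)$. So $H^1(W,\Fp)\otimes\sigma$ has dimension at least $\nu n+\nu$.
\end{proof}

\end{document}
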